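\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{{\bf z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\tU}{\widetilde{U}}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\begin{document}

\title[Automorphisms of enveloping algebras]{Free quotients of automorphism groups of enveloping algebras in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

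\begin{abstract}
Let $\g$ be a complex simple Lie algebra of rank at least two, and let $U$ be an infinite-dimensional quotient of $U(\g)$ without zero divisors, for example $U(\g)$ itself or a minimal primitive quotient. We prove that $\Aut U$ maps onto a free group of infinite rank. In particular, $\Aut U$ is not generated by exponentials of locally nilpotent derivations, even together with all other locally finite automorphisms. Hence Dixmier's generation theorem for the primitive quotients of $U(\mathfrak{sl}(2))$ extends to no other simple Lie algebra. A formula for automorphisms that are not products of locally finite ones is given.

\medskip\noindent 2020 MSC: 17B35, 16W20, 16S32 \\

\noindent Keywords and phrases: enveloping algebra, primitive quotient, wild automorphism, locally nilpotent derivation
\end{abstract}

\maketitle

\section*{Introduction}
The enveloping algebra $U(\g)$ of a complex simple Lie algebra has two evident sources of automorphisms. One is the algebraic group $\Aut \g$. The other is exponentiation: every element $h$ for which $\ad h$ is locally nilpotent gives an automorphism $\exp(\ad h)$. The same construction applies to the minimal primitive quotients $U_\chi = U(\g)/U(\g)\ker\chi$, where $\chi$ is a central character. The generation problem asks whether all automorphisms of these algebras are products of the evident ones.

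The problem has been studied mostly for $\g=\mathfrak{sl}(2)$. After treating the first Weyl algebra in \cite{D1}, J. Dixmier proved in \cite{D2} that $\Aut U_\chi$ is generated by the exponentials of the powers of root vectors. O. Fleury, \cite{Fl}, presented this group as an amalgamated product. These results were later extended to generalized Weyl algebras and to their Poisson analogues, see \cite{BJ}, \cite{C}, \cite{NU}. On the other hand, A. Joseph, \cite{J}, showed that Dixmier's list of generators does not suffice for $U(\mathfrak{sl}(2))$ itself. In higher rank the known results concern mainly finite groups of automorphisms. They include the rigidity theorem of J. Alev and P. Polo, \cite{AP}, and the theorem of A. Tikaradze, \cite{T1}, that every finite subgroup of $\Aut U(\g)$ embeds in $\Aut\g$; see also \cite{T2}. To our knowledge, the generation problem has remained open for $U(\g)$ and $U_\chi$ for every $\g$ of rank at least two. Its commutative counterpart is the exponential generators conjecture for polynomial rings, \cite{E}.

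In this paper we solve the problem, in the negative, for all these algebras. We show that if $\g$ has rank at least two and $U$ is any infinite-dimensional quotient of $U(\g)$ without zero divisors, then \emph{$\Aut U$ maps onto a free group of infinite rank}. A homomorphism to a free group is trivial on all exponentials, on all elements of finite order, and on all algebraic subgroups. Therefore these automorphisms do not generate $\Aut U$, and adding finitely many others does not help. In particular, Dixmier's theorem characterizes $\mathfrak{sl}(2)$ among the simple Lie algebras. The proof is uniform in the type of $\g$ and in the ideal. It also applies to rings of differential operators and to the enveloping algebras of many non-semisimple Lie algebras.

Our main tools are localization and exponential twists. A suitable localization of $U$ has the first Weyl algebra as a tensor factor. The other factor is noncommutative, and we do not need to identify it: a maximality argument is enough to control its ad-nilpotent elements. Twisting a weighted degree by the exponential of a function with poles, we obtain a degree function on $U$ for which the ad-nilpotent elements of positive degree have leading terms of only two kinds. This divides $\Aut U$ into two parts. The translates of the division do not cross one another, and the homomorphism to a free group records the translates that lie between an automorphism and the identity. Weighted degrees on the Weyl algebra go back to \cite{D1}, and the passage from a locally nilpotent derivation to its leading part is the method of L. Makar-Limanov, \cite{ML}.

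The paper is arranged as follows. Section 2 contains the facts we need on derivations, one lemma on polynomials in four variables, and a construction of homomorphisms to free groups. In Section 3 we localize $U$, define the twisted degree functions, and find the leading terms of the ad-nilpotent elements. In Section 4 we compare the translates of these degree functions, construct the required automorphisms, and prove the main result, Theorem \ref{thm-main}. Section 5 gives the applications to enveloping algebras and to differential operators.

\section{Notation and Conventions}

We work over $\C$, and associative algebras are unital. An element $h$ of an algebra $A$ is \emph{ad-nilpotent} in $A$ if $\ad h=[h,\cdot\,]$ is locally nilpotent on $A$. In this case we write $\theta_h=\exp(-\ad h)$, so that
$$
\theta_h(f)=f+[f,h]+\tfrac12[[f,h],h]+\cdots.
$$
An automorphism of $A$ is \emph{locally finite} if every element of $A$ lies in a finite-dimensional invariant subspace. By $\mathbb F_\infty$ we denote the free group of countably infinite rank. Multi-indices are written in bold, for example $\bxi^{\bf k}=\xi_1^{k_1}\cdots\xi_m^{k_m}$.

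We call an algebra \emph{admissible} if it is a finitely generated domain of finite Gelfand--Kirillov dimension and contains, as a Lie subalgebra, a finite-dimensional simple Lie algebra of rank at least two whose adjoint action on the whole algebra is locally finite. In Sections 3 and 4, $U$ is a fixed admissible algebra and $G=\Aut U$.

\section{Preliminaries}

\subsection{Locally nilpotent derivations} \label{subsec-lnd}
Let $D$ be a locally nilpotent derivation of a commutative domain $S$. Then $S$ embeds in a polynomial ring $L[t]$ over an algebraically closed field so that $D$ becomes $d/dt$; see Chapter 1 in \cite{Fr}. It follows that $D$ annihilates every factor of a nonzero element of $\ker D$, and that $Ds=0$ whenever $s$ divides $Ds$.

Let now $D$ be a locally nilpotent derivation of an arbitrary algebra $B$. If $\eta\in B$ is central and $D\eta=1$, then Taylor's formula shows that $B$ is the polynomial ring $(\ker D)[\eta]$.

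\subsection{Ad-nilpotent elements} \label{subsec-adnil}
Pairwise commuting ad-nilpotent elements of an algebra $A$ generate a subalgebra that consists of ad-nilpotent elements. If $A$ is a domain, a commutative multiplicative set of nonzero ad-nilpotent elements is a left and right Ore set; see Chapter 4 in \cite{KL}. The inverses of its elements are ad-nilpotent in the localization, and so is every ad-nilpotent element of $A$ that commutes with the set.

Suppose that $p,y\in A$ are ad-nilpotent and $[p,y]=1$. Taylor's formula for the commuting derivations $[p,\cdot\,]$ and $[\,\cdot,y]$ shows that every element of $A$ is uniquely a finite sum $\sum c_{ij}y^ip^j$ in which all $c_{ij}$ commute with $p$ and $y$.

\subsection{Initial forms of polynomials}
In this subsection $a,Y,P,\eta$ are commuting variables and $d\geq2$ is an integer. For a nonzero $F\in\C[a,Y,P,\eta]$ set
\begin{equation} \label{eq-star}
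F^*=F\left(a,\;Y,\;P+(d+1)\frac{Y^d}{a},\;\eta-\frac{Y^{d+1}}{a^2}\right),
\end{equation}
and let $\ini(F)$ be the part of $F^*$ of lowest total degree in $P$ and $\eta$. The polynomial $\Theta=(d+1)a\eta+YP$ satisfies $\Theta^*=\Theta$.

\begin{lemma} \label{lem-initial}
For every nonzero $F$ we have $\ini(F)\in\C[a,\,Y/a,\,aP,\,a\eta]$.
\end{lemma}
\begin{proof}
Consider the two gradings in which $(a,Y,P,\eta)$ have degrees $(1,1,d-1,d-1)$ and $(0,1,d,d+1)$. Both are preserved by $F\mapsto F^*$, so we may assume that $F$ is bihomogeneous, say of degrees $N_1$ and $N_2$. The map $\ini$ is multiplicative, and $\ini(\Theta)=\Theta$ is bihomogeneous and belongs to the required ring. Thus we may also assume that the irreducible polynomial $\Theta$ does not divide $F$.

Put $f(t)=F(1,1,(d+1)t,-t)$. The two gradings define an action of a two-dimensional torus, and the translates of the line $t\mapsto(1,1,(d+1)t,-t)$ are dense in the hypersurface $\Theta=0$. Hence $f\neq0$. If $\ell$ is the degree of $\ini(F)$ in $P$ and $\eta$, then $(t-1)^\ell$ divides $f$.

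A monomial $a^sY^iP^j\eta^k$ of $F$ contributes to the coefficient of $t^{j+k}$ in $f$, and
$$
N_2=i+dj+(d+1)k\geq d(j+k),\qquad N_2-N_1=j+2k-s\leq d(j+k).
$$
So the exponents that occur in $f$ lie in an interval of length $N_1/d$. Therefore $N_1\geq d\ell$.

Finally, let $a^sY^iP^j\eta^k$, $s\in\Z$, be a monomial of $\ini(F)$. Then $j+k=\ell$ and $s+i+(d-1)\ell=N_1\geq d\ell$. The monomial equals $a^{s+i-\ell}(Y/a)^i(aP)^j(a\eta)^k$, and $s+i-\ell\geq0$.
\end{proof}

\subsection{Nested subsets and free groups} \label{subsec-nested}
Let a group $G$ act on a set $\mathcal W$ with countably many orbits. Suppose that a subset $H_w\subset G$ is given for every $w\in\mathcal W$, and that $H_{\psi w}=\psi H_w$ for all $\psi\in G$. We say that $w$ \emph{separates} two elements of $G$ if $H_w$ contains exactly one of them. Consider the following conditions.
\begin{itemize}
\item[(N)] For all $w,w'$, one of the sets $H_w$, $G\setminus H_w$ is disjoint from one of the sets $H_{w'}$, $G\setminus H_{w'}$.
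\item[(F)] Any two elements of $G$ are separated by only finitely many $w$.
\end{itemize}
If (F) holds and $\Omega\subset\mathcal W$ is an orbit, we set
$$
\varepsilon_\Omega(\psi)=\#\{w\in\Omega \mid \psi\in H_w,\ 1\notin H_w\}-\#\{w\in\Omega\mid 1\in H_w,\ \psi\notin H_w\}.
$$
The next lemma is a form of M. Dunwoody's construction of a tree from a nested family of sets, \cite{Du}. We give a direct proof.

\begin{lemma} \label{lem-free}
Assume {\rm (N)} and {\rm (F)}. Then there is a homomorphism $\pi$ from $G$ to a countable free group $\mathbb F$ such that every $\varepsilon_\Omega$ is the composition of $\pi$ with a homomorphism $\mathbb F\to\Z$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ consist of the sets $H_w$ and their complements, with $\emptyset$ and $G$ omitted. Let $\mathbb F$ be generated by symbols $[H]$, $H\in\mathcal H$, subject to the relations $[\psi H]=[H]$ and $[G\setminus H]=[H]^{-1}$, and to $[H]=1$ whenever $G\setminus H$ is a left translate of $H$. This is a countable free group.

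By (N) and (F), the members of $\mathcal H$ that contain $\psi'$ but not $\psi$ form a finite chain. Let $c(\psi,\psi')$ be the product of their symbols, from the largest set to the smallest. Given $\psi_1,\psi_2,\psi_3$, let $\mathcal H_i$ be the chain of the sets that contain $\psi_i$ and neither of the other two elements, and let $c_i$ be the analogous product over $\mathcal H_i$. The sets that contain $\psi_j$ but not $\psi_i$ are the complements of the members of $\mathcal H_i$, together with the members of $\mathcal H_j$. The former are the larger ones, because they contain the third element. Hence $c(\psi_i,\psi_j)=c_i^{-1}c_j$, and so
$$
c(\psi_1,\psi_3)=c(\psi_1,\psi_2)\,c(\psi_2,\psi_3).
$$
Since $c$ is invariant under left translations, $\pi(\psi)=c(1,\psi)$ is a homomorphism. The assignment
$$
[H]\mapsto\#\{w\in\Omega\mid H_w=H\}-\#\{w\in\Omega\mid H_w=G\setminus H\}
$$
respects the relations of $\mathbb F$, and its composition with $\pi$ is $\varepsilon_\Omega$.
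\end{proof}

\section{Localization and twisted degree functions}
The goal of this section is Proposition \ref{prop-leading}. It describes the leading terms of all ad-nilpotent elements of $U$ for a special sequence of degree functions.

\subsection{The localization of $U$} \label{subsec-loc}
Every simple Lie algebra of rank at least two contains $\mathfrak{sl}(3)$ or $\mathfrak{sp}(4)$. We fix such a subalgebra $\mathfrak s$ of the simple Lie algebra given in $U$. Its root vectors are ad-nilpotent in $U$. The roots of $\mathfrak s$ lie in a plane and so are cyclically ordered, and root vectors of consecutive roots commute. Choose root vectors $x,e,y$ of three consecutive roots so that
$$
[x,y]=e.
$$
For $\mathfrak{sp}(4)$ the middle root is long. In both cases $e$ is, up to a scalar, the only root vector of $\mathfrak s$ that commutes with both $x$ and $y$.

Since $U$ is a domain, $e$ is transcendental over $\C$. Extend $z_1=e$ to a \emph{maximal} family $\z=(z_1,\dots,z_m)$ of pairwise commuting, algebraically independent, ad-nilpotent elements of $U$ that commute with $x$ and $y$. This is possible because $m$ is bounded by the Gelfand--Kirillov dimension of $U$.

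Let $\tU$ be the localization of $U$ at $\C[\z]\setminus\{0\}$, and set $p=e^{-1}x$. Then $[p,y]=1$, and all elements of $\C(\z)[y]$ and $\C(\z)[p]$ are ad-nilpotent in $\tU$. Let $C$ be the centralizer of $p$ and $y$ in $\tU$, so that
$$
\tU=\bigoplus_{i,j\geq0}Cy^ip^j.
$$
The maps $\delta_i=[\,\cdot,z_i]$ are commuting locally nilpotent derivations of $C$. We denote their common kernel by $C_0$ and the center of $C_0$ by $K$. For a nonzero $c\in C$, let $\ord c$ be the largest $|{\bf k}|$ for which $\boldsymbol{\delta}^{\bf k}(c)\neq0$, and define the \emph{symbol}
$$
\sigma(c)=\sum_{|{\bf k}|=\ord c}\frac{1}{{\bf k}!}\,\boldsymbol{\delta}^{\bf k}(c)\,\bxi^{\bf k}\in C_0[\bxi].
$$
As $C_0[\bxi]$ is a domain, the Leibniz rule gives $\sigma(cc')=\sigma(c)\sigma(c')$.

\begin{lemma} \label{lem-core}
The algebra $K$ is an algebraic field extension of $\C(\z)$, and its elements are ad-nilpotent in $\tU$. Every element of $C_0$ that is ad-nilpotent in $C_0$ belongs to $K$.
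\end{lemma}
\begin{proof}
Let $c$ be ad-nilpotent in $C_0$. Since $\ad c$ commutes with all $\delta_i$, a suitable power of it lowers the order of any given element of $C$, or annihilates it. Hence $c$ is ad-nilpotent in $C$, and therefore in $\tU$. Choose a nonzero $r\in\C[\z]$ with $rc\in U$. Then $rc$ is ad-nilpotent and commutes with $x$, $y$, and $\z$. By the maximality of $\z$, the element $c$ is algebraic over $\C(\z)$.

The minimal polynomial of $c$ is irreducible, because $C_0$ is a domain, and hence separable. So the left and right multiplications by $c$ are commuting semisimple $\C(\z)$-linear operators on $C_0$. Their difference is both semisimple and locally nilpotent, and thus $c\in K$. The argument applies to every element of $K$, which proves the first assertion as well.
\end{proof}

\subsection{Weighted degrees}
Let $\alpha$ and $\beta$ be positive elements of a totally ordered abelian group. We grade the polynomial ring $C_0[\bxi,Y,P]$ by giving $C_0$, $Y$, $P$, and $\xi_i$ the degrees $0$, $\alpha$, $\beta$, and $\alpha+\beta$. For a nonzero $f=\sum c_{ij}y^ip^j\in\tU$, the \emph{$(\alpha,\beta)$-degree} $\deg f$ and the \emph{leading term} $\bar f$ are the degree and the top homogeneous part of $\sum\sigma(c_{ij})Y^iP^j$. We set $\deg0=-\infty$.

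Leading terms are multiplicative. For a subalgebra $A\subset\tU$, we identify the associated graded algebra $\gr A$ with the span of the leading terms of the elements of $A$. The algebra $\gr C$ does not depend on $\alpha$ and $\beta$. The center of $\gr\tU=(\gr C)[Y,P]$ is $\mathcal Z[Y,P]$, where
$$
\mathcal Z=\gr C\cap K[\bxi].
$$

For $r\in\C(\z)$ put $\Delta_r=\sum_i\frac{\partial r}{\partial z_i}\frac{\partial}{\partial\xi_i}$. The map $[\,\cdot,r]$ lowers the order on $C$ and induces the derivation $\Delta_r$ of $\gr C$. Together with $[p,y]=1$, this gives
\begin{equation} \label{eq-bracket}
\deg[f,g]\leq\deg f+\deg g-\alpha-\beta\qquad\mbox{for }g=ry^k\mbox{ and for }g=rp^k.
\end{equation}
For $g=ry^k$, the derivation of $\gr\tU$ induced by $[\,\cdot,g]$ is
\begin{equation} \label{eq-induced}
krY^{k-1}\frac{\partial}{\partial P}+Y^k\Delta_r.
\end{equation}

\subsection{The exponential twist} \label{subsec-twist}
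Set $q=z_1\cdots z_m$. We choose a nonzero polynomial $b\in q\,\C[\z]$ as follows. If $\Delta_q\mathcal Z=0$, we take $b=q$. Suppose that $\Delta_q\mathcal Z\neq0$. The graded $K$-algebra $\mathcal Z$ is stable under all $\partial/\partial\xi_i$. So, by differentiating and then dividing by an element of $K$, we find $\eta_0\in\mathcal Z$ that is homogeneous linear in $\bxi$ and satisfies $\Delta_q\eta_0=1$. We write $\eta_0=\sigma(c)$ and take $b$ such that $bc\in U$. In both cases we fix
$$
a=q^J-1,\qquad\mbox{where $J-2$ is the total degree of $b$ in $\z$.}
$$

For an integer $d\geq3$, let $\Gamma_d$ be the free abelian group $\Z\alpha\oplus\Z\beta$, ordered lexicographically by means of the map $i\alpha+j\beta\mapsto(i+dj,-j)$. Thus
$$
(d-1)\alpha<\beta<d\alpha,
$$
and every element of $\Gamma_d$ is smaller than some multiple of $\alpha$. The $(\alpha,\beta)$-leading term of an element is obtained from its $(1,d)$-leading term by keeping the part of lowest total degree in $\bxi$ and $P$.

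For the rest of this section we fix $d$. Unless we indicate otherwise, degrees and leading terms refer to $\alpha,\beta\in\Gamma_d$. We put
$$
g=a^{-1}y^{d+1},\qquad A=\theta_g(U)\subset\tU.
$$
The automorphism $\theta_g$ fixes $C_0[y]$ pointwise. In particular, $\C[\z]\subset A$ and $\C(\z)A=\tU$.

\begin{lemma} \label{lem-central}
Let $h\neq0$ be ad-nilpotent in $A$. Then $\bar h\in\mathcal Z[Y,P]$, and
\begin{equation} \label{eq-shift}
\deg[h,f]\leq\deg h+\deg f-\alpha-\beta\qquad\mbox{for all }f\in\tU.
\end{equation}
\end{lemma}
\begin{proof}
The spaces $\tU_k=\bigoplus_{i-j=k}Cy^ip^j$ form a $\Z$-grading of the algebra $\tU$, and the degrees of the nonzero elements of $\tU_k$ lie in $k\alpha+\Z(\alpha+\beta)$. Write $h=\sum h_k$ accordingly. If $\bar h_k$ is central and $f\in\tU_l$, then $[h_k,f]\in\tU_{k+l}$ has degree less than $\deg h_k+\deg f$. This degree is therefore at most $\deg h_k+\deg f-\alpha-\beta$.

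Let $h'$ be the sum of the components $h_k$ whose leading terms are not central. If $\deg h'\leq\deg h-\alpha-\beta$, both assertions follow. Suppose that $\deg h'>\deg h-\alpha-\beta$. Then $\ad h$ raises degrees by at most $\deg h'$, and the derivation of degree $\deg h'$ that it induces is $\ad\overline{h'}$. This derivation is locally nilpotent on $\gr A$ and linear over $\C(\z)$. Hence each element of $C_0$ is annihilated by a power of it.

Consequently, the value of the polynomial $\overline{h'}$ at any complex point $(\bxi,Y,P)$ is ad-nilpotent in $C_0$. By Lemma \ref{lem-core} all these values lie in $K$, so $\overline{h'}$ is central. But the nonzero components of $h$ have distinct degrees, so $\overline{h'}$ is the leading term of one of the summands of $h'$. This is a contradiction.
\end{proof}

For $h$ as in the lemma, $\ad h$ induces a derivation $D_h$ of $\gr\tU$ of degree $\deg h-\alpha-\beta$. This derivation preserves $\gr A$ and is locally nilpotent there. Directly from the definitions,
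\begin{equation} \label{eq-dh}
D_h(z_i)=\frac{\partial\bar h}{\partial\xi_i},\qquad D_h(Y)=\frac{\partial\bar h}{\partial P},\qquad D_h(P)=-\frac{\partial\bar h}{\partial Y}.
\end{equation}

\begin{proposition} \label{prop-leading}
Let $h\neq0$ be ad-nilpotent in $A$. Then $\bar h=cY^k$ or $\bar h=cP^k$ for some $c\in K$ and $k\geq0$.
\end{proposition}
\begin{proof}
Write $D=D_h$. The commutative domain $S=\gr A\cap\mathcal Z[Y,P]$ contains $\C[\z]$, and $D$ restricts to a locally nilpotent derivation of $S$. The main point is to prove that $Dq=0$. Since $Dq=\Delta_q\bar h$, this is clear if $\Delta_q\mathcal Z=0$. In Steps 1 and 2 we therefore assume that $\Delta_q\mathcal Z\neq0$.

\emph{Step 1: the shape of $\bar h$.} The algebra $U[b^{-1}]$ contains $q^{-1}$ and $p$. By \S\ref{subsec-adnil}, its associated graded algebra for the $(1,d)$-degree is $B[Y,P]$, where $B=\gr(C\cap U[b^{-1}])$. The central element $\eta=\eta_0/(Jq^{J-1})$ of $B$ satisfies $\Delta_a\eta=1$. Hence $B=M[\eta]$, where $M$ is the kernel of $\Delta_a$ in $B$.

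By \eqref{eq-bracket}, the automorphism $\theta_g$ preserves the $(1,d)$-degree. By \eqref{eq-induced}, it acts on $(1,d)$-leading terms as the exponential of
$$
(d+1)\frac{Y^d}{a}\frac{\partial}{\partial P}-\frac{Y^{d+1}}{a^2}\Delta_a.
$$
On $M[Y,P,\eta]$ this is the $M$-linear substitution $F\mapsto F^*$ of \eqref{eq-star}. So the leading terms of the elements of $A[b^{-1}]$ are exactly the parts of lowest degree in $\bxi,P$ of the polynomials $F^*$, where $F\in M[Y,P,\eta]$ is nonzero and $(1,d)$-homogeneous.

First take for $F$ the elements $Y$, $P$, $aP-(d+1)Y^d$, $\Theta$, and the homogeneous elements of $M\cap\mathcal Z$. We obtain
\begin{equation} \label{eq-lower}
Y,\ Y^d/a,\ aP,\ \Theta\in S[b^{-1}],\qquad M\cap\mathcal Z\subset S[b^{-1}].
\end{equation}
Next take an arbitrary $F$. Finitely generated $\C[a]$-submodules of $M$ are free, so we can write $F=\sum\mu_iF_i$, where $F_i\in\C[a,Y,P,\eta]$ and the $\mu_i\in M$ are homogeneous in $\bxi$ and linearly independent over $\C[a]$. The lowest part of $F^*$ is then a sum of some of the products $\mu_i\ini(F_i)$. By Lemma \ref{lem-initial} it lies in $M[Y/a,aP,a\eta]$. In particular,
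\begin{equation} \label{eq-upper}
\bar h=\sum\mu_{ijk}\,(Y/a)^i(aP)^j(a\eta)^k,\qquad\mu_{ijk}\in M.
\end{equation}
The monomials in $Y,P,\eta$ are central, and they are linearly independent over the kernel of $\Delta_a$ in $C_0[\bxi]$. Since $\bar h$ commutes with $C_0$, so do all $\mu_{ijk}$. Thus $\mu_{ijk}\in M\cap\mathcal Z$.

\emph{Step 2: $Dq=0$.} Suppose that $Dq\neq0$, and embed $S$ in $L[t]$ as in \S\ref{subsec-lnd}. Let $\nu\geq1$ be the degree of $q$ in $t$. Each $z_i$ divides $q$, so $b$ has at most $(J-2)\nu$ roots. The polynomial $a=q^J-1$ has degree $J\nu$. A root of $a$ of multiplicity $k\geq2$ is a root of $dq/dt$ of multiplicity $k-1\geq k/2$. So the multiple roots of $a$ have total multiplicity at most $2(\nu-1)$, and $a$ has more than $(J-2)\nu$ simple roots. Choose a simple root $t_0$ of $a$ with $b(t_0)\neq0$.

Let $\mathcal O\subset L(t)$ be the local ring at $t_0$. It contains $S[b^{-1}]$, and $a$ generates its maximal ideal. By \eqref{eq-lower} we have $Y\in\mathcal O$ and $Y^d\in a\mathcal O$, whence $Y/a\in\mathcal O$. Also $aP\in\mathcal O$, and
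$$
(d+1)a\eta=\Theta-(Y/a)(aP)\in\mathcal O.
$$
Now \eqref{eq-dh} and \eqref{eq-upper} give
$$
\frac{da}{dt}=\Delta_a\bar h=a\sum k\,\mu_{ijk}\,(Y/a)^i(aP)^j(a\eta)^{k-1}\in a\mathcal O.
$$
This is impossible, because $t_0$ is a simple root of $a$.

\emph{Step 3: conclusion.} From $Dq=0$ we get $Dz_i=0$ for all $i$, so $\bar h$ does not involve $\bxi$. As $\alpha$ and $\beta$ are linearly independent, $\bar h=cY^iP^j$ with $c\in K$. The derivation $D$ is locally nilpotent on the domain $\C(\z)S=\mathcal Z[Y,P]$. If $i$ and $j$ were both positive, $Y$ would divide the nonzero element $DY=jcY^iP^{j-1}$, contrary to \S\ref{subsec-lnd}.
\end{proof}

\section{Walls and free quotients}

\subsection{Walls and colors}
For $d\geq3$ and $f\in U$ define
$$
w_d(f)=\deg\theta_g(f),\qquad g=a^{-1}y^{d+1},
$$
where the degree has values in $\Gamma_d\cup\{-\infty\}$.

\begin{definition}
A \emph{wall of level $d$} is a function $w=w_d\circ\psi$ with $\psi\in G$. A nonzero ad-nilpotent element $h\in U$ is \emph{neutral} for $w$ if $w(h)=0$, \emph{white} if $w(h)=k\alpha$ with $k\geq1$, and \emph{black} if $w(h)=k\beta$ with $k\geq1$. In the last two cases we say that $h$ is \emph{colored} and write $|h|_w=k$.
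\end{definition}

By Proposition \ref{prop-leading} there are no other possibilities for $w(h)$. Every wall satisfies $w(ff')=w(f)+w(f')$ and $w(f+f')\leq\max(w(f),w(f'))$, and $w(f)\geq0$ for $f\neq0$. The group $G$ acts on the set $\mathcal W$ of all walls by $\psi w=w\circ\psi^{-1}$, with one orbit for each level. We set
$$
R_w=\{h\mbox{ ad-nilpotent}\mid w(h)\leq0\},\qquad T_w=\{h\mbox{ ad-nilpotent}\mid w(h)<\beta\}.
$$

\begin{lemma} \label{lem-wall}
Let $w$ be a wall and let $h,h',u,v$ be ad-nilpotent in $U$.
\begin{itemize}
\item[(i)] $w([h,f])\leq w(h)+w(f)-\alpha-\beta$ for all $f\in U$.
\item[(ii)] If $h$ and $h'$ have opposite colors and $0\leq i\leq|h'|_w$, then $(\ad h)^ih'\neq0$ and
$$
w((\ad h)^ih')=w(h')+i(w(h)-\alpha-\beta).
$$
In particular, commuting colored elements have the same color.
\item[(iii)] $R_w$ and $T_w$ are commutative algebras of transcendence degrees $m$ and $m+1$, respectively.
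\item[(iv)] Let $w(u)=\alpha$, $w(v)=\beta$, and $0\neq f\in U$. Then $w(f)$ is the largest element $i\alpha+j\beta+k(\alpha+\beta)$ such that
$$
(\ad v)^i(\ad u)^j(\ad r_1)\cdots(\ad r_k)f\neq0\quad\mbox{for some }r_1,\dots,r_k\in R_w.
$$
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $w=w_d$, and then replace $U$ and $w$ by $A$ and $\deg$. Part (i) is \eqref{eq-shift}.

(ii) Let $\bar h=cY^k$ and $\overline{h'}=c'P^l$. The derivation $D_h$ annihilates $Y$ and $\C(\z)$, hence also $K$, and $D_hP=-kcY^{k-1}$. So for $i\leq l$ the element $D_h^i\overline{h'}$ is a nonzero multiple of $Y^{i(k-1)}P^{l-i}$, and it is the leading term of $(\ad h)^ih'$. The other case is symmetric.

(iii) An element $h$ of degree less than $\beta$ lies in $C_0[y]$. If it is ad-nilpotent in $A$, then it commutes with $C_0$ by \eqref{eq-shift}, so $h\in K[y]$. Conversely, the elements of $K[y]$ are ad-nilpotent by Lemma \ref{lem-core}. Thus $R_w=K\cap A$, and $T_w$ consists of the elements of $K[y]\cap A$ of degree less than $d$ in $y$. Here, and whenever we treat $T_w$ as an algebra, we mean the algebra that it generates. This algebra lies between $\C[\z,y]$ and $K[y]$, which proves (iii).

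(iv) By (i), every element $i\alpha+j\beta+k(\alpha+\beta)$ with the stated property is at most $w(f)$. Choose a term $c\,\bxi^{\bf k}Y^iP^j$ of $\bar f$ with $|{\bf k}|$ maximal. Then $(\ad z_1)^{k_1}\cdots(\ad z_m)^{k_m}f$ has leading term $\pm{\bf k}!\,cY^iP^j$. The derivations $D_u$ and $D_v$ have negative degrees and so annihilate $C_0$. On $C_0[Y,P]$ they are nonzero $K$-multiples of $\partial/\partial P$ and $\partial/\partial Y$. Hence $D_v^iD_u^j(cY^iP^j)\neq0$, and $w(f)$ is attained.
\end{proof}

By (ii) and (iii), any set of pairwise commuting ad-nilpotent elements that generates an algebra of transcendence degree greater than $m$ contains colored elements, and they all have the same color. We call this the color of the set. In particular, $T_w$ has a color for every wall $w'$.

\begin{lemma} \label{lem-color}
For every wall $w$, the set $\Sigma=\{x,y,z_1,\dots,z_m\}$ contains colored elements, and they all have the same color.
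\end{lemma}
\begin{proof}
The elements $x$ and $y$ do not commute, so they are not both neutral. Since each $z_i$ commutes with all of $\Sigma$, it remains to show that $x$ and $y$ cannot have opposite colors. Suppose that they do. As $(\ad x)^2y=(\ad y)^2x=0$, Lemma \ref{lem-wall}(ii) gives $\{w(x),w(y)\}=\{\alpha,\beta\}$. By Lemma \ref{lem-wall}(i), every neutral element then commutes with $x$ and $y$. Hence all root vectors of $\mathfrak s$ are colored, with the possible exception of $e$. Going around the cycle of roots in the direction that avoids $e$, we join $x$ to $y$ by a chain of colored elements in which neighbors commute. So $x$ and $y$ have the same color, a contradiction.
\end{proof}

Applying the lemma to $w\circ\psi$, we may define the \emph{color of $\psi\in G$} for $w$ as the color of the colored elements of $\psi(\Sigma)$. It coincides with the color of $\psi(\C[\z,y])$. We put
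$$
H_w=\{\psi\in G\mid\psi\mbox{ is black for }w\}.
$$
Then $H_{\psi w}=\psi H_w$, so we are in the setting of \S\ref{subsec-nested}.

\subsection{Comparison of two walls}
The following lemma plays the part that the inequality of J. Behrstock, \cite{B}, plays for mapping class groups.

\begin{lemma} \label{lem-compare}
Let $w$ and $w'$ be walls, and let $h$ be an ad-nilpotent element that is colored for both. Suppose that $h$ and $T_w$ have opposite colors for $w'$.
\begin{itemize}
\item[(i)] We have $w(h)\geq|h|_{w'}\,\beta$.
\item[(ii)] Suppose in addition that $h$ and $T_{w'}$ have opposite colors for $w$. Then $R_w=R_{w'}$, and there are ad-nilpotent elements $u,v$ with $w(u)=w'(u)=\alpha$ and $w(v)=w'(v)=\beta$. If $w$ and $w'$ have the same level, then $w=w'$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Since $w_d(y)=\alpha$, there is $u_0\in T_w$ with $w(u_0)=\alpha$. The set $u_0+R_w\subset T_w$ generates an algebra of transcendence degree $m+1$, so it contains an element $u\notin R_{w'}$. Then $w(u)=\alpha$, and $u$ and $h$ have opposite colors for $w'$. By Lemma \ref{lem-wall}(ii) for $w'$, we have $(\ad u)^kh\neq0$ with $k=|h|_{w'}$. By Lemma \ref{lem-wall}(i), each application of $\ad u$ lowers $w$ by at least $\beta$. Hence $w(h)\geq k\beta$.

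(ii) Applying (i) in both directions, we find that $w(h)=k\beta$ and $w'(h)=k\beta$ for the same $k$. If there were $r\in R_w\setminus R_{w'}$, the argument in (i) with $r$ in place of $u$ would give $w(h)\geq k(\alpha+\beta)$. So $R_w\subset R_{w'}$, and by symmetry $R_w=R_{w'}$.

The element $u$ chosen in (i) is white for $w'$, say $w'(u)=j\alpha$. Put $h_i=(\ad u)^ih$ for $0\leq i\leq k$. By Lemma \ref{lem-wall}(ii),
$$
w(h_i)=(k-i)\beta,\qquad w'(h_i)=(k-i)\beta+i(j-1)\alpha.
$$
The operator $\ad h_i$ is an iterated commutator of $\ad u$ and $\ad h$. Thus Lemma \ref{lem-wall}(i) gives
$$
w([h_i,f])\leq w(f)+(k-i-1)\beta-\alpha\qquad\mbox{for all }f\in U.
$$
So $\ad h_{k-1}$ and $\ad h_k$ lower $w$ by at least $\alpha$, and therefore $h_{k-1}$ and $h_k$ are ad-nilpotent. Now $h_k\in R_w=R_{w'}$ forces $j=1$, and we can take $v=h_{k-1}$. The last assertion follows from Lemma \ref{lem-wall}(iv).
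\end{proof}

\begin{corollary} \label{cor-unique}
Let $h$ and $h'$ have opposite colors for a wall $w$. If a wall $w'$ of the same level satisfies $w'(h)=w(h)$ and $w'(h')=w(h')$, then $w'=w$.
\end{corollary}
\begin{proof}
Let $h$ be black and $h'$ white. Since $w(h')<|h'|_{w'}\,\beta$, Lemma \ref{lem-compare}(i) shows that $T_w$ is white for $w'$. By symmetry, $T_{w'}$ is white for $w$. Hence Lemma \ref{lem-compare}(ii) applies to $h$.
\end{proof}

\begin{proposition} \label{prop-nested}
The sets $H_w$, $w\in\mathcal W$, satisfy conditions {\rm (N)} and {\rm (F)}.
\end{proposition}
\begin{proof}
(N) Let $w\neq w'$ and $\psi\in G$. The vector space $\psi(\C[\z,y])$ lies in neither $R_w$ nor $R_{w'}$, so it does not lie in their union. Thus some ad-nilpotent element has the same colors as $\psi$ for both $w$ and $w'$. It is therefore enough to find a pair of colors that no ad-nilpotent element has.

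If no $h$ satisfies the hypotheses of Lemma \ref{lem-compare}(ii), we are done. Otherwise the levels $d$ of $w$ and $d'$ of $w'$ are different, say $d<d'$. By Lemmas \ref{lem-compare}(ii) and \ref{lem-wall}(iv), for each $f\neq0$ the values $w(f)$ and $w'(f)$ are the maxima of one and the same subset of $\Z\alpha\oplus\Z\beta$ in the orders of $\Gamma_d$ and $\Gamma_{d'}$. If $w(f)=l\beta$ and $w'(f)=k\alpha$ with $k,l\geq1$, this gives $d'l\leq k\leq dl$, which is impossible. So no element is black for $w$ and white for $w'$.

(F) Given $\psi,\psi'\in G$, choose $\ell$ such that $(\ad h)^\ell h'=0$ for all $h,h'$ in the finite set $\psi(\Sigma)\cup\psi'(\Sigma)$. Let $w$ be a wall of level $d$ for which, say, $\psi$ is white and $\psi'$ is black. The elements $\psi(x)$ and $\psi(y)$ do not commute, so one of them lies outside $T_w$. Call it $h$. It is white and $w(h)\geq\beta$, so $|h|_w\geq d$. Choose a black element $h'\in\psi'(\Sigma)$. By Lemma \ref{lem-wall}(ii), $|h|_w<\ell$ and $|h'|_w<\ell$. Hence there are only finitely many possibilities for $d$, $h$, $h'$, $w(h)$, and $w(h')$. By Corollary \ref{cor-unique} these data determine $w$.
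\end{proof}

We write $\varepsilon_d$ for the function $\varepsilon_\Omega$ attached to the orbit of the walls of level $d$. By Lemma \ref{lem-free}, it is a homomorphism $G\to\Z$.

\subsection{The automorphisms $\varphi_n$}
It remains to show that infinitely many of the $\varepsilon_d$ are linearly independent. As in M. Nagata's example, \cite{N}, we compose automorphisms of a localization in such a way that the denominators cancel. Fix $n\geq2$ and let $d=2n-1$. For a positive even integer $N$ set
$$
s=a^N,\qquad v=y^2+sx,\qquad g=a^{-1}y^{2n},\qquad g'=a^{-1}v^n.
$$
With $\tau=\theta_{y^3/(3es)}$ we have $v=\tau(sx)$ and $g'=\tau(a^{-1}s^nx^n)$. So $v$ and $g'$ are ad-nilpotent in $\tU$, and we can define
\begin{equation} \label{eq-phi}
\varphi_n=\theta_g^{-1}\theta_{g'}=\exp\left(\ad\frac{y^{2n}}{a}\right)\exp\left(-\ad\frac{(y^2+a^Nx)^n}{a}\right).
\end{equation}

\begin{lemma} \label{lem-integral}
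If $N$ is large enough, then $\varphi_n(U)=U$.
\end{lemma}
\begin{proof}
Let $f\in U[a^{-1}]$ be nonzero, of $(1,2)$-degree $\ell$. By \eqref{eq-bracket}, $\tau$ preserves the $(1,2)$-degree, so the $(n,1)$-degree of $\tau^{-1}(f)$ is at most $n\ell$. Again by \eqref{eq-bracket}, $\ad(a^{-1}s^nx^n)$ lowers the $(n,1)$-degree. Hence $(\ad g')^{n\ell+1}f=0$ for every $N$.

We can therefore truncate the series for $\theta_{g'}^{\pm1}(f)$ and $\theta_g^{\pm1}(f)$ at an order independent of $N$, and then expand the powers of $y^2+sx$. The terms without $s$ cancel in the difference $\theta_{g'}^{\pm1}(f)-\theta_g^{\pm1}(f)$. So this difference is a finite sum of products
\begin{equation} \label{eq-words}
f_0\,s\,f_1\,s\cdots s\,f_k,\qquad k\geq1,
\end{equation}
where the number of summands and the elements $f_i\in U[a^{-1}]$ do not depend on $N$. Since $\theta_g$ fixes $s$ and preserves $U[a^{-1}]$, the same is true of
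$$
\varphi_n(f)-f=\theta_g^{-1}\bigl(\theta_{g'}(f)-\theta_g(f)\bigr)\quad\mbox{and}\quad\varphi_n^{-1}(f)-f=\bigl(\theta_{g'}^{-1}-\theta_g^{-1}\bigr)\bigl(\theta_g(f)\bigr).
$$
For large $N$ all $f_ia^{N/2}$ and $a^{N/2}f_i$ lie in $U$, and then so do the products \eqref{eq-words}. It remains to let $f$ run over a finite set of generators of $U$.
\end{proof}

For each $n$ we fix such an $N$ and regard $\varphi_n$ as an element of $G$.

\begin{proposition} \label{prop-count}
Let $d=2n-1$. Then $\varepsilon_d(\varphi_n)=1$, and $\varepsilon_{d'}(\varphi_n)=0$ for all $d'>d$.
\end{proposition}
\begin{proof}
Denote by $x',y',v'$ the images of $x,y,v$ under $\varphi_n$, and put $r=na^{N-1}e\in\C[\z]$. The automorphism $\varphi_n$ fixes $\z$. Using $[v,y]=se$ and $\theta_{g'}(v)=v$, we compute
\begin{equation} \label{eq-images}
y'=y-r(v')^{n-1},\qquad v'=y^2+sx-2ry^d=(y')^2+sx'.
\end{equation}
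In particular, $[v',y]=[v',y']=se$, and this element commutes with $v'$, $y$, and $y'$.

We have $w_d(y)=\alpha$ and $w_d(v')=\deg v=\beta$, and hence $w_d(y')=(n-1)\beta$. So the identity is white for $w_d$ and $\varphi_n$ is black. It suffices to show that $w_d$ is the only wall of level at least $d$ that separates them.

Let $w$ be such a wall, of level $d'\geq d$. Each $z_i$ belongs to both $\Sigma$ and $\varphi_n(\Sigma)$, so it is neutral for $w$. Thus $w(r)=w(s)=0$. Each of $y,y',v'$ commutes with $\z$ and is transcendental over $\C[\z]$, because $w_d$ is positive on it. Therefore all three are colored for $w$, and $y$ and $y'$ have opposite colors. Let $y''\in\{y,y'\}$ be the one whose color is opposite to that of $v'$. By Lemma \ref{lem-wall}(ii), $\{w(v'),w(y'')\}=\{\alpha,\beta\}$.

If $w(v')=\alpha$, then $w(y-y')=(n-1)\alpha<\beta=w(y'')$. This gives $w(y)=w(y')$, a contradiction. Hence $w(v')=\beta$ and $w(y'')=\alpha$.

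If $y''=y'$, then \eqref{eq-images} and $2\alpha<\beta$ give $w(x')=\beta$. So $x'$ is black and $y'$ is white, contrary to Lemma \ref{lem-color} for $w\circ\varphi_n$. Hence $w(y)=\alpha$.

If $d'>d$, then $d\alpha<\beta$ in $\Gamma_{d'}$, and \eqref{eq-images} gives $w(x)=\beta$. This again contradicts Lemma \ref{lem-color}. Hence $d'=d$. Now $w$ and $w_d$ agree on $y$ and $v'$, and $w=w_d$ by Corollary \ref{cor-unique}.
\end{proof}

Lemma \ref{lem-free} and Propositions \ref{prop-nested} and \ref{prop-count} together give our main result.

\begin{theorem} \label{thm-main}
Let $U$ be a finitely generated domain of finite Gelfand--Kirillov dimension. Suppose that $U$ contains a finite-dimensional simple Lie algebra of rank at least two whose adjoint action on $U$ is locally finite. Then there is a surjective homomorphism $\pi:\Aut U\to\mathbb F_\infty$ such that $\pi(\varphi_n)\neq1$ for all $n\geq2$.
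\end{theorem}
\begin{proof}
Let $\pi$ be the homomorphism of Lemma \ref{lem-free}. Its image is a countable free group, by the Nielsen--Schreier theorem, and all $\varepsilon_d$ factor through this image. By Proposition \ref{prop-count}, the homomorphisms $\varepsilon_3,\varepsilon_5,\varepsilon_7,\dots$ are linearly independent and $\pi(\varphi_n)\neq1$. Hence the image has infinite rank.
\end{proof}

\section{Applications to the generation problem}
For an algebra $U$, let $E(U)$ be the subgroup of $\Aut U$ generated by all locally finite automorphisms. This is a normal subgroup. It contains the exponentials of all locally nilpotent derivations and all automorphisms of finite order. If $U$ is a quotient of the enveloping algebra of a finite-dimensional Lie algebra, then $E(U)$ also contains the automorphisms induced by those of the Lie algebra.

\begin{corollary} \label{cor-exp}
If $U$ is admissible, then $\Aut U/E(U)$ maps onto $\mathbb F_\infty$, and $\varphi_n\notin E(U)$ for all $n\geq2$. In particular, $\Aut U$ is not generated, even as a normal subgroup, by $E(U)$ and finitely many further elements.
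\end{corollary}
\begin{proof}
We must check that $\pi$ is trivial on $E(U)$. A locally finite automorphism preserves a finite-dimensional subspace $V$ that generates $U$. The automorphisms of $U$ that preserve $V$ form an algebraic subgroup of $GL(V)$. Its identity component has finite index and is generated by homomorphic images of $(\C,+)$. A free group has no torsion and no nontrivial divisible subgroups, so $\pi$ is trivial on this algebraic group.
\end{proof}

\subsection{The case of enveloping algebras}
Recall that an ideal is \emph{completely prime} if the quotient by it is a domain.

\begin{corollary} \label{cor-env}
Let $\mathfrak a$ be a finite-dimensional Lie algebra and let $I$ be a completely prime ideal of $U(\mathfrak a)$. Suppose that some simple subalgebra of $\mathfrak a$ of rank at least two is not contained in $I$. Then Theorem \ref{thm-main} and Corollary \ref{cor-exp} apply to $U(\mathfrak a)/I$. In particular, if $\g$ is simple of rank at least two, they apply to $U(\g)$ and to all its infinite-dimensional quotients without zero divisors.
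\end{corollary}
\begin{proof}
The simple subalgebra embeds in $U(\mathfrak a)/I$, and its adjoint action preserves the terms of the standard filtration. The Gelfand--Kirillov dimension of the quotient is at most $\dim\mathfrak a$. So $U(\mathfrak a)/I$ is admissible.
\end{proof}

By \eqref{eq-phi}, the automorphisms $\varphi_n$ of $U(\g)$ fix the center pointwise. They are wild for every notion of tameness in which the elementary automorphisms are locally finite. For the minimal primitive quotients we obtain a complete answer to the generation problem.

\begin{corollary}
Let $\g$ be a simple Lie algebra and $\chi$ a central character. The following are equivalent.
\begin{itemize}
\item[(i)] $\g\simeq\mathfrak{sl}(2)$.
\item[(ii)] $\Aut U_\chi$ is generated by the automorphisms $\exp(\ad h)$ with $h$ ad-nilpotent.
\item[(iii)] $\Aut U_\chi/E(U_\chi)$ is finitely generated.
\item[(iv)] $\Aut U_\chi$ does not map onto $\mathbb F_\infty$.
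\end{itemize}
\end{corollary}
\begin{proof}
Let $e_+$ and $e_-$ be the standard root vectors of $\mathfrak{sl}(2)$. Dixmier's theorem, \cite{D2} (see also \cite{BJ}), states that $\Aut U_\chi$ is generated by the automorphisms $\exp(\lambda\ad e_\pm^k)$ with $\lambda\in\C$ and $k\geq1$. So (i) implies (ii), and (ii) clearly implies (iii) and (iv). The algebra $U_\chi$ is an infinite-dimensional domain for every $\g$ and $\chi$; see \S8.4 in \cite{D3}. If (i) fails, then (iii) and (iv) fail by Corollary \ref{cor-env}.
\end{proof}

\begin{remark}
Our argument does not cover primitive ideals that are not completely prime, since leading terms are then no longer multiplicative. Nor does it cover the semisimple Lie algebras all of whose simple ideals are $\mathfrak{sl}(2)$, since these contain no root vectors $x,e,y$ as in \S\ref{subsec-loc}.
\end{remark}

\subsection{The case of differential operators}
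The ring $\mathcal D(X)$ of differential operators on a smooth irreducible affine variety $X$ is a finitely generated domain of Gelfand--Kirillov dimension $2\dim X$. If an algebraic group acts on $X$, its Lie algebra maps to $\mathcal D(X)$ and acts there locally finitely by commutators. This gives the following.

\begin{corollary}
If a connected simple algebraic group of rank at least two acts nontrivially on $X$, then $\Aut\mathcal D(X)/E(\mathcal D(X))$ maps onto $\mathbb F_\infty$.
\end{corollary}

We close with an example in which the choices of Section 3 can be written down. Let $\ell\geq2$ and $\lambda\in\C$. Let $U$ be the algebra of differential operators in $t_1,\dots,t_\ell$ generated by
$$
\partial_i,\qquad t_i\partial_j,\qquad t_i(t_1\partial_1+\cdots+t_\ell\partial_\ell+\lambda),\qquad1\leq i,j\leq\ell.
$$
This is the quotient of $U(\mathfrak{sl}(\ell+1))$ that acts by twisted differential operators on $\mathbb P^\ell$. Take $x=\partial_\ell$, $y=t_\ell\partial_1$, and $\z=(\partial_1,\dots,\partial_{\ell-1})$. The family $\z$ is maximal, because the centralizer of $x$, $y$, and $\z$ is $\C[\z]$. In \S\ref{subsec-twist} we can take $c=-q^{-1}(t_1\partial_1+t_\ell\partial_\ell)$ and $b=q$, so that
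$$
a=(\partial_1\cdots\partial_{\ell-1})^{\ell+1}-1.
$$
Hence, for all large even $N$, the map
$$
\exp\left(\ad\frac{t_\ell^4\partial_1^4}{a}\right)\exp\left(-\ad\frac{(t_\ell^2\partial_1^2+a^N\partial_\ell)^2}{a}\right)
$$
restricts to an automorphism of $U$ that is not a product of locally finite automorphisms of $U$.

\end{document}
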